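\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[The monodromy of the quantum spectrum]
{The monodromy of the quantum spectrum of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

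\begin{document}

\begin{abstract}
Quantum multiplication by the divisor class on the Hilbert scheme of $n$ points in the plane has one eigenvalue for each partition of $n$. We follow these eigenvalues around real circles attached to roots of unity and show that their Galois group is the full symmetric group. From this we prove the generation conjecture of Maulik and Oblomkov: divisors have simple joint spectrum on the equivariant quantum cohomology of the Hilbert scheme of an $A_\ell$-resolution. The same holds for many other toric surfaces, including $\PP^2$. We also prove the nondegeneracy conjecture of Iribar L\'opez, Pandharipande and Tseng.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The divisor operator}

The equivariant quantum cohomology of $\Hilb_n(\CC^2)$ is governed by a single operator, which depends on two torus weights $t_1,t_2$ and a quantum parameter $q$. Our aim is to find the \emph{Galois group} of this operator, and to use it to rule out linear relations between eigenvalues.

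Let $\Lambda=\CC[p_1,p_2,\ldots]$ be the ring of symmetric functions and $\Lambda_n$ its part of degree $n$. For $k>0$ let $\alpha_{-k}$ be multiplication by $p_k$ and let $\alpha_k=k\,\partial/\partial p_k$. Write $\hbar=t_1+t_2$, $z=-q$ and $\KK=\CC(t_1,t_2)$. The operator is
\begin{equation}\label{eq:M}
M=\frac12\sum_{k,l>0}\bigl(\alpha_{-k-l}\alpha_k\alpha_l-t_1t_2\,\alpha_{-k}\alpha_{-l}\alpha_{k+l}\bigr)
+\hbar\sum_{k>0}\omega_k(z)\,\alpha_{-k}\alpha_k ,
\end{equation}
acting on $\Lambda_n$, where
\[
\omega_k(z)=\frac k2\,\frac{1+z^k}{1-z^k}-\frac12\,\frac{1+z}{1-z}.
\]
Okounkov and Pandharipande \cite{OP} identify $M$ with quantum multiplication by $-D$, where $D$ is the first Chern class of the tautological bundle. Its eigenvalues are power series $e_\lambda\in\KK[[z]]$ indexed by the partitions $\lambda$ of $n$. They are distinct, as one sees by setting $t_2=0$, which makes $M$ triangular. So $D$ generates the quantum cohomology, although in general it does not generate the classical cohomology.

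\subsection{The main result}

Maulik and Oblomkov \cite{MOb1} calculate quantum multiplication by divisors on $\Hilb_n(S)$ when $S$ is the minimal resolution of the $A_\ell$ singularity. Their \emph{generation conjecture} says that the joint eigenspaces of these operators are one dimensional. The determination of the quantum cohomology ring in \cite{MOb1}, and the solution of the relative Donaldson--Thomas theory of $S\times\PP^1$ in \cite{MOb2}, are conditional on it. Maulik and Okounkov \cite{MOk} ask the same question for all Nakajima varieties and answer it for framed sheaves on the plane. To our knowledge the conjecture for $A_\ell$ has remained open.

\begin{Theorem}\label{thm:generation}
Let $S$ be a smooth toric surface. Suppose that its fan has convex two dimensional support and contains no pair of two dimensional cones $\sigma,-\sigma$. Then for every $n$ the operators of equivariant quantum multiplication by divisors on $\Hilb_n(S)$ have simple joint spectrum. Hence divisors generate the small equivariant quantum cohomology over the fraction field of its coefficient ring.
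\end{Theorem}

The fan of the $A_\ell$-resolution subdivides a strictly convex cone, so this proves the generation conjecture for all $\ell$ and $n$. The theorem also applies to the minimal resolutions of all other cyclic quotient singularities, to $\PP^2$, and to the Hirzebruch surfaces other than $\PP^1\times\PP^1$.

At a boundary point of the space of quantum parameters, the eigenvalues of $-D$ on $\Hilb_n(S)$ become sums of series $e_\lambda$, with one term for each torus fixed point of $S$. The difficulty is to show that different sums are different. We do this with the following theorem. Let $L_n\subset\KK((z))$ be the field generated over $\KK(z)$ by the $e_\lambda$ with $|\lambda|=n$, and let $G_n=\Gal(L_n/\KK(z))$.

\begin{Theorem}\label{thm:galois}
The group $G_n$ consists of all permutations of the partitions of $n$.
\end{Theorem}

In particular the quantum cohomology of $\Hilb_n(\CC^2)$ over $\KK(z)$ is a field, and for $n\ge4$ no eigenvalue of $M$ can be expressed in radicals.

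\subsection{Gromov--Witten theory in genus one}

Iribar L\'opez, Pandharipande and Tseng \cite{IPT} calculate the genus one invariant of $\Hilb_n(\CC^2)$ with a single divisor insertion. They show that it determines the whole genus one theory provided that a Wronskian formed from the eigenvalues of $M$ is not zero. This is their \emph{nondegeneracy conjecture}, which they check for small $n$. It also follows from Theorem~\ref{thm:galois}.

\begin{Theorem}\label{thm:wronskian}
Let $n\ge2$ and let $N$ be the number of partitions of $n$. The series $e_\lambda$ together with the constant $1$ are linearly independent over $\KK$. Consequently, for every $j\ge0$,
\[
\det\Bigl(\bigl(q\tfrac{d}{dq}\bigr)^{i}e_\lambda\Bigr)_{j\le i<j+N,\ |\lambda|=n}\ne0 .
\]
\end{Theorem}

\subsection{Real monodromy}

Our strategy comes from White's work on the Gaudin model \cite{White}. There the spectrum is an unramified covering of the real points of a compactified parameter space. Real loops which cross the boundary act by combinatorial rules, and once pushed into the complex domain they give elements of the Galois group. The method is extended to all semisimple Lie algebras in \cite{HKRW}, and the size of the resulting groups is studied in \cite{LR}.

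Here the relevant boundary consists of the exceptional curves obtained by blowing up the points where $\hbar=0$ and $z$ is a root of unity, say of order $b$. On such a curve $M$ becomes a real symmetric pencil. We show that the real points of the curve form a loop which acts by a cycle on every $b$-block of weight one. Every partition lies in such a block, with $b$ its largest hook length. These cycles are enough to spread one transposition over the whole symmetric group, in the manner familiar from Harris \cite{Harris}.

The pencil does not see enough to label the sheets, because $M$ has repeated eigenvalues at $\hbar=0$. The main technical step, Proposition~\ref{prp:labels}, uses the unit of quantum cohomology to show that the labels survive the blow-up.

Bezrukavnikov and Okounkov have proposed that monodromy of this kind is described by wall-crossing bijections, which for the Hilbert scheme are built from the Mullineux involution \cite{Losev}. See \cite{qMull} for recent work on the related monodromy of the quantum differential equation. We use neither of these results, and we do not determine the monodromy on blocks of higher weight.

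\subsection{Outline}

Section~\ref{sec:prelim} recalls the combinatorics of ribbons and the facts we need about the quantum product. In Section~\ref{sec:zero} we study ramification near $z=0$ and find a transposition in $G_n$. Section~\ref{sec:wall} calculates the monodromy at a root of unity. The three theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The box $(i,j)$ of a partition lies in row $i$ and column $j$. Its \emph{$t$-content} is $(j-1)t_1+(i-1)t_2$. We put $c(\lambda)=\sum_{(i,j)\in\lambda}(j-i)$. The number of parts of $\mu$ is $\ell(\mu)$, and $\zz_\mu$ is the order of the centraliser of a permutation of cycle type $\mu$. Define a symmetric bilinear form by
\[
\langle p_\mu,p_\nu\rangle=\delta_{\mu\nu}\,\zz_\mu\,(-t_1t_2)^{-\ell(\mu)} .
\]
When $t_1t_2=-1$ this is the Hall form, for which the Schur functions $s_\lambda$ are orthonormal and $\alpha_k$ is adjoint to $\alpha_{-k}$. In that case the first sum in \eqref{eq:M} is the cut-and-join operator $C$, which satisfies $Cs_\lambda=c(\lambda)s_\lambda$.

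\subsection{Ribbons and blocks}

In this subsection $t_1t_2=-1$. References are \cite[Section~2.7]{JK} and \cite[Chapter~I]{Mac}. The \emph{beads} of $\lambda$ are the integers $\lambda_i-i$ for $i\ge1$, and the other integers are \emph{gaps}. Two partitions whose sets of beads differ by a translation are equal. Adding a ribbon of size $k$ moves a bead from some position $y$ to a gap $y+k$, and increases $c$ by $ky+k(k+1)/2$. By the Murnaghan--Nakayama rule, $\alpha_{-k}$ and $\alpha_k$ act on Schur functions by adding and removing ribbons of size $k$ in all possible ways, with signs. The number of removable ribbons of size $k$ is the number $h_k(\lambda)$ of hooks of length $k$.

\begin{Lemma}\label{lem:diagonal}
If $|\lambda|=|\nu|$ and $c(\lambda)=c(\nu)$, then $\langle s_\nu,\alpha_{-k}\alpha_ks_\lambda\rangle=\delta_{\lambda\nu}h_k(\lambda)$.
\end{Lemma}

\begin{proof}
The left side is a signed count of the partitions $\rho$ from which both $\lambda$ and $\nu$ are obtained by adding a ribbon of size $k$. The increase in $c$ determines the bead of $\rho$ which is moved, so there is no such $\rho$ unless $\lambda=\nu$. In that case all signs are positive.
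\end{proof}

Fix $b\ge2$. The \emph{weight} of $\lambda$ is $w(\lambda)=\sum_{b\mid k}h_k(\lambda)$, and a \emph{core} is a partition of weight zero. Let $\gamma$ be a core, and let $y_1<\dots<y_b$ be its largest beads in the $b$ residue classes modulo $b$. Its beads are exactly the numbers $y_i-bm$ with $m\ge0$. Let $\gamma^{(i)}$ be obtained by moving $y_i$ to $y_i+b$. We call $\{\gamma^{(1)},\ldots,\gamma^{(b)}\}$ the \emph{block} of $\gamma$. The partitions of weight one form the disjoint union of these blocks. Put
\[
P_\gamma(y)=\prod_{i=1}^b\bigl(y-c(\gamma^{(i)})\bigr).
\]

\begin{Lemma}\label{lem:blocks}
Let $\gamma$ be a core.
\begin{enumerate}[(i)]
\item We have $c(\gamma^{(1)})<\dots<c(\gamma^{(b)})$, and $P_\gamma$ determines $\gamma$.
\item The partition $\gamma^{(b)}$ is obtained by adding $b$ boxes to the first row of $\gamma$, and $\gamma^{(1)}$ by adding $b$ boxes to its first column.
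\end{enumerate}
\end{Lemma}

\begin{proof}
We have $c(\gamma^{(i)})-c(\gamma^{(j)})=b(y_i-y_j)$. This gives the inequalities, and shows that $P_\gamma$ determines the beads of $\gamma$ up to translation. For (ii), $y_b$ is the largest bead of $\gamma$ and $y_1+b$ is its smallest gap.
\end{proof}

\subsection{The quantum product}

Let $T=(\CC^\times)^2$. Identify $H^*_T(\Hilb_n(\CC^2),\CC)$ with $\Lambda_n[t_1,t_2]$ by means of the Nakajima basis, normalised as in \cite{OP}. The class $p_\mu$ has degree $n-\ell(\mu)$, the $t_i$ have degree one, and the unit is $\one=p_1^n/n!$. The following facts are in \cite{OP}. For (i), which holds for all symplectic resolutions, see also \cite{BMO}.

\begin{Theorem}\label{thm:facts}
The small equivariant quantum product $*$ has the following properties.
\begin{enumerate}[(i)]
\item It is a commutative, associative product on $\Lambda_n[t_1,t_2][[z]]$ with unit $\one$, homogeneous with $z$ in degree zero. It agrees with the cup product modulo $z$ and modulo $\hbar$. Each operator $a*$ is self-adjoint for $\langle\,,\rangle$.
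\item The operator $(-D)*$ is $M$, and it has distinct eigenvalues. All structure constants of $*$ lie in $\KK(z)$.
\item The fixed points of $T$ are indexed by the partitions of $n$. The Chern roots of the dual tautological bundle restrict at $\lambda$ to the $t$-contents of the boxes of $\lambda$.
\item The class of the fixed point $\lambda$ is proportional to the Jack function indexed by $\lambda$ with parameter $-t_1/t_2$, after the substitution $p_k\mapsto t_1p_k$.
\end{enumerate}
\end{Theorem}

Over $\KK$ the fixed point classes are multiples of the primitive idempotents of the cup product. These lift uniquely to idempotents for $*$ over $\KK[[z]]$. By definition $e_\lambda$ is the eigenvalue of $M$ on the lift indexed by $\lambda$.

\begin{Lemma}\label{lem:poles}
The structure constants of $*$ lie in $\CC(z)[t_1,t_2]$. In particular there is a finite set $Z\subset\CC^\times$ such that $*$ is regular on $B=\CC^2\times(\CC\setminus Z)$.
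\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:facts}(i), a structure constant is a homogeneous polynomial in $t_1,t_2$ with coefficients in $\CC[[z]]$. By (ii), its value at a general point $(t_1,t_2)$ is rational in $z$. The coefficients are linear combinations of finitely many such values.
\end{proof}

\subsection{Monodromy}\label{sec:monodromy}

Let $B^\circ\subset B$ be the Zariski open set on which $(\Lambda_n,*)$ is semisimple. The joint eigenlines of the operators $a*$ form an unramified covering of $B^\circ$. On the punctured line
\[
B_0=\{(1,-1)\}\times(\CC\setminus Z)
\]
the product is the cup product. It is semisimple there, since a partition is determined by the multiset of numbers $j-i$ attached to its boxes. By Theorem~\ref{thm:facts}(iv) its eigenlines are the $\CC s_\lambda$. So $B_0\subset B^\circ$, and near $B_0$ the sheets of the covering are labelled by partitions.

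Near $(1,-1,0)$, the eigenvalue of $M$ on the sheet $\lambda$ has Taylor series $e_\lambda$. We use the same symbol for its continuation along $B_0$. Analytic continuation preserves polynomial relations over $\KK(z)$. Therefore any loop in $B^\circ$ based at a point of $B_0$ permutes the labels by an element of $G_n$.

\section{Ramification at the classical limit}\label{sec:zero}

In this section $n\ge2$. We locate poles of the coefficients of $e_\lambda$ as functions of $t_1$ and $t_2$. For $\tau\in\CC^2$ let $\Oo_\tau$ be the local ring of $\CC[t_1,t_2]$ at $\tau$. Let $F_\tau\subset\KK((z))$ be the fraction field of $\Oo_\tau[[z]]$. It contains $\KK(z)$.

\subsection{Unramified sheets}

\begin{Lemma}\label{lem:hensel}
Suppose that at $t=\tau$ the multiset of $t$-contents of $\lambda$ differs from that of every other partition of $n$. Then $e_\lambda\in\Oo_\tau[[z]]$.
\end{Lemma}

\begin{proof}
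By Theorem~\ref{thm:facts}(iii) there is a linear combination $a$ of tautological Chern classes such that $a|_\lambda-a|_\nu$ is a unit of $\Oo_\tau$ for all $\nu\ne\lambda$. The characteristic polynomial of $a*$ reduces modulo $z$ to $\prod_\nu(y-a|_\nu)$. By Hensel's lemma it factors over $\Oo_\tau[[z]]$ as $(y-\rho)f(y)$, where $\rho\equiv a|_\lambda$ and $f(\rho)$ is a unit. Then $f(a*)/f(\rho)$ is the projection onto the eigenline $\lambda$, and its entries lie in $\Oo_\tau[[z]]$. The trace of its product with $M$ is $e_\lambda$.
\end{proof}

\subsection{A ramified sheet}

\begin{Lemma}\label{lem:first-order}
The coefficient of $z$ in $e_{(n)}$ is
\[
\frac{n(n-1)\,t_1\hbar}{t_2-(n-1)t_1}.
\]
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:facts}(iv) and the formula for a Jack function with one row \cite[VI.10]{Mac}, the eigenline $(n)$ is spanned at $z=0$ by
\[
J=\sum_{|\mu|=n}(-t_2)^{\ell(\mu)}p_\mu/\zz_\mu .
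\]
The coefficient of $z$ in $M$ is $M_1=\hbar(\alpha_{-1}\alpha_1-n)$. As $M$ is self-adjoint, the coefficient we want is $\langle J,M_1J\rangle/\langle J,J\rangle$.

Put $\theta=-t_2/t_1$. We have $\sum_\mu\theta^{\ell(\mu)}X^{|\mu|}/\zz_\mu=(1-X)^{-\theta}$. Weighting each term by the number of parts of $\mu$ equal to $1$ gives $\theta X(1-X)^{-\theta}$. Hence
\[
\langle J,J\rangle=\binom{\theta+n-1}{n},\qquad
\langle J,\alpha_{-1}\alpha_1J\rangle=\theta\binom{\theta+n-2}{n-1}.
\]
The coefficient is therefore $\hbar\bigl(n\theta/(\theta+n-1)-n\bigr)$, which is the stated value.
\end{proof}

\begin{Proposition}\label{prp:ramification}
Let $Q_n\subset\RR^2$ be the cone spanned by $(1,n-1)$ and $(n-1,1)$, and let $\tau\in\RR^2$ be nonzero.
\begin{enumerate}[(i)]
\item If $\tau\notin Q_n\cup-Q_n$, then $L_n\subset F_\tau$.
\item If $\tau$ is a multiple of $(1,n-1)$, then $e_{(n)}\notin F_\tau$, while $e_\lambda\in F_\tau$ for every partition $\lambda$ other than $(n)$ and $(n-1,1)$.
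\item If $\tau$ is a multiple of $(n-1,1)$, then $L_n\not\subset F_\tau$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) By Lemma~\ref{lem:hensel} it is enough to recover a partition from its $t$-contents at $\tau$. We may change the sign of $\tau$, and we may swap its coordinates by transposing partitions. So assume $\tau_1>0>\tau_2$ or $\tau_2>(n-1)\tau_1\ge0$. In the first case the largest $t$-content is $(\lambda_1-1)\tau_1$. This determines the first row, which we remove before repeating the argument. In the second case the $t$-contents in row $i$ are exactly those lying in the interval $[(i-1)\tau_2,\,i\tau_2)$.

(ii) Up to a common factor, the $t$-content of $(i,j)$ is $(j-1)+(n-1)(i-1)$. If $\lambda\ne(n)$ then $j-1<n-1$ for all its boxes, so they are recovered by division with remainder. The partition $(n)$ has the same $t$-contents as $(n-1,1)$. So Lemma~\ref{lem:hensel} applies to every partition except these two.

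The ring $\Oo_\tau[[z]]$ is regular local, hence integrally closed, and $e_{(n)}$ is integral over it. If $e_{(n)}$ were in $F_\tau$ it would lie in $\Oo_\tau[[z]]$, contradicting Lemma~\ref{lem:first-order}.

(iii) This follows from (ii), since $M$ is symmetric in $t_1$ and $t_2$.
\end{proof}

\begin{Corollary}\label{cor:transposition}
The transposition of $(n)$ and $(n-1,1)$ belongs to $G_n$.
\end{Corollary}

\begin{proof}
Take $\tau=(1,n-1)$. Restriction embeds $\Gal(L_nF_\tau/F_\tau)$ in $G_n$. By Proposition~\ref{prp:ramification}(ii) this subgroup is nontrivial and fixes all other partitions.
\end{proof}

\section{Crossing a root of unity}\label{sec:wall}

In this section we fix $b$ with $2\le b\le n$ and a primitive $b$-th root of unity $\zeta$. Weights, cores and blocks refer to $b$. We work near $(1,-1)$ on the curve $t_1t_2=-1$, where $\hbar$ is a local coordinate and $\langle\,,\rangle$ is the Hall form.

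\subsection{The limiting pencil}

Introduce coordinates $(u,x)$ on the blow-up of the point $(\hbar,z)=(0,\zeta)$ by
\[
\hbar=ux,\qquad z=\zeta e^{-x}.
\]
The function $x\,\omega_k(\zeta e^{-x})$ is holomorphic at $x=0$. Its value there is $1$ if $b\mid k$ and $0$ otherwise. So
\begin{equation}\label{eq:chart}
M(u,x)=C+u\sum_{k>0}x\,\omega_k(\zeta e^{-x})\,\alpha_{-k}\alpha_k
\end{equation}
is holomorphic along the exceptional curve $x=0$, and
\[
M(u,0)=C+uH,\qquad H=\sum_{b\mid k}\alpha_{-k}\alpha_k .
\]
For a core $\gamma$ of size $n-b$, let $W_\gamma\subset\Lambda_n$ be spanned by the Schur functions in its block. Let $W$ be the sum of the $W_\gamma$.

\begin{Lemma}\label{lem:pencil}
The pencil $C+uH$ preserves $W^\perp$ and each $W_\gamma$. Its characteristic polynomial on $W_\gamma$ is $P_\gamma(y)-uP_\gamma'(y)$. For all but finitely many $u\in\CC$, every root of this polynomial is a simple eigenvalue of $C+uH$ on the whole of $\Lambda_n$.
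\end{Lemma}

\begin{proof}
On $W_\gamma$ only the term $k=b$ of $H$ acts nontrivially. There are signs $\epsilon_i$ with $\alpha_bs_{\gamma^{(i)}}=\epsilon_is_\gamma$ and $\alpha_{-b}s_\gamma=\sum_j\epsilon_js_{\gamma^{(j)}}$. So $H$ preserves $W_\gamma$ and acts there by the rank one matrix $(\epsilon_i\epsilon_j)$. The characteristic polynomial is
\[
P_\gamma(y)\Bigl(1-u\sum_i\frac1{y-c(\gamma^{(i)})}\Bigr)=P_\gamma(y)-uP'_\gamma(y).
\]
The pencil is symmetric, so it also preserves $W^\perp$.

By Lemma~\ref{lem:blocks}(i), $P_\gamma$ and $P'_\gamma$ are coprime. So $P_\gamma-uP'_\gamma$ is irreducible in $\CC[y,u]$. By the same lemma, different cores give different polynomials. Near $u=0$ the roots have the form $c(\gamma^{(i)})+u+o(u)$. By first order perturbation theory and Lemma~\ref{lem:diagonal}, the eigenvalues on $W^\perp$ have the form $c(\lambda)+w(\lambda)u+o(u)$ with $w(\lambda)\ne1$. Hence $P_\gamma-uP'_\gamma$ divides the characteristic polynomial on $\Lambda_n$ exactly once, which gives the last claim.
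\end{proof}

\begin{Lemma}\label{lem:real}
The map $y\mapsto u=P_\gamma(y)/P'_\gamma(y)$ from $\PP^1$ to $\PP^1$ is unramified over $\PP^1(\RR)$. The monodromy around $\PP^1(\RR)$, in the direction of increasing $u$, sends $c(\gamma^{(i)})$ to $c(\gamma^{(i+1)})$, with indices taken modulo $b$.
\end{Lemma}

\begin{proof}
The function $1/u=\sum_i(y-c(\gamma^{(i)}))^{-1}$ has $b$ simple real poles, a simple zero at infinity, and negative derivative at all other real points. So it restricts to a covering $\PP^1(\RR)\to\PP^1(\RR)$ of degree $b$, without critical points. The complex map also has degree $b$, so there are no other points over $\PP^1(\RR)$. As $u$ goes once around the circle, $y$ increases from one zero of $P_\gamma$ to the next.
\end{proof}

\subsection{Labelling the sheets}

A sheet has a label along $u=0$ by Section~\ref{sec:monodromy}, and an eigenvalue of the pencil has a label along $x=0$. We have to compare the two at the origin, where $M=C$ has repeated eigenvalues and where the other operators $a*$ might be singular.

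\begin{Proposition}\label{prp:labels}
Let $\lambda$ belong to the block of $\gamma$. The function $e_\lambda$, defined near the points $(0,x)$ with $x\ne0$ small, extends holomorphically to a neighbourhood of $(u,x)=(0,0)$. Its restriction to $x=0$ is the root of $P_\gamma-uP_\gamma'$ which equals $c(\lambda)$ at $u=0$.
\end{Proposition}

\begin{proof}
We work on a bidisc $\Omega$ centred at the origin, which we shrink when necessary. By Lemma~\ref{lem:poles} we may assume that each $a*$, for $a\in\Lambda_n$, is holomorphic on $\Omega^*=\Omega\cap\{x\ne0\}$.

\emph{Step 1: isolating weight one.} This is Kato's reduction process \cite[II.2.3]{Kato}. For each eigenvalue $c$ of $C$, let $\Pi_c(u,x)$ be the spectral projection of $M(u,x)$ for the eigenvalues close to $c$. It is holomorphic on $\Omega$. The operator $\Pi_c(M-c)\Pi_c$ vanishes when $u=0$, so
\[
Y=u^{-1}\sum_c\Pi_c(M-c)\Pi_c
\]
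is holomorphic on $\Omega$. At $u=0$ it equals $\sum_c\Pi_c(\partial_uM)\Pi_c$. By \eqref{eq:chart} and Lemma~\ref{lem:diagonal}, $Y(0,x)$ is diagonal in the Schur basis and $Y(0,0)s_\lambda=w(\lambda)s_\lambda$.

Let $\Pi(u,x)$ be the spectral projection of $Y$ for the eigenvalues close to $1$. It is holomorphic on $\Omega$, and $\Pi(0,x)$ is the orthogonal projection onto $W$. At each point with $u\ne0$ it is a polynomial in $M$. This has two consequences. First, $\Pi$ commutes with $M$ on $\Omega$ and with every $a*$ on $\Omega^*$. Second, $\Pi(u,0)$ preserves $W$ and $W^\perp$. Its ranks on these spaces are constant in $u$, so it too is the orthogonal projection onto $W$.

\emph{Step 2: the operators $(a*)\Pi$ extend holomorphically to $\Omega$.} On each block $C$ has distinct eigenvalues, so the eigenlines of $C+uH$ in that block tend to the lines $\CC s_\nu$ as $u\to0$. The number $n!\,\langle s_\nu,\one\rangle$ counts standard tableaux of shape $\nu$, so it is not zero. Using Lemma~\ref{lem:pencil}, choose a small $u_0\neq0$ such that the eigenvalues of $C+u_0H$ on $W$ are simple on $\Lambda_n$ and none of their eigenvectors is orthogonal to $\one$.

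Near $(u_0,0)$ these eigenvectors continue to holomorphic eigenvectors $\psi$ of $M(u,x)$, which form a basis of the image of $\Pi$. Let $x\ne0$. As $a*$ commutes with $M$, we have $a*\psi=\xi\psi$ for a scalar $\xi$. Self-adjointness gives
\[
\xi\,\langle\psi,\one\rangle=\langle a*\psi,\one\rangle=\langle\psi,a*\one\rangle=\langle\psi,a\rangle .
\]
So $\xi$ is bounded near $(u_0,0)$, and hence so is $(a*)\Pi$. Now expand $(a*)\Pi$ on $\Omega^*$ as a Laurent series in $x$, with coefficients holomorphic in $u$. The coefficients of the negative powers vanish near $u_0$, so they vanish identically.

\emph{Step 3: separating the sheets.} Choose $a$ such that the cup product with $a$ at $(t_1,t_2)=(1,-1)$ has distinct nonzero eigenvalues. Let $A$ be the extension of $(a*)\Pi$ to $\Omega$. Along $u=0$ it is the constant operator $(a\,\cup)\,\Pi(0,0)$. So $s_\lambda$ is an eigenvector of $A(0,0)$ for a simple nonzero eigenvalue. It continues to a holomorphic eigenvector $\psi_\lambda(u,x)$ of $A$ near the origin, with $\psi_\lambda(0,x)=s_\lambda$.

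For $x\ne0$ every operator of quantum multiplication commutes with $A$, so $\psi_\lambda$ spans the sheet labelled $\lambda$. The operator $M$ commutes with $A$ on all of $\Omega$, and its eigenvalue on $\psi_\lambda$ is the required extension of $e_\lambda$. Finally, for small $u$ the component of $\psi_\lambda(u,0)$ in $W_\gamma$ is nonzero. Hence $e_\lambda(u,0)$ is an eigenvalue of $C+uH$ on $W_\gamma$, and it equals $c(\lambda)$ at $u=0$.
\end{proof}

\subsection{Wall crossing}

\begin{Theorem}\label{thm:wall}
There is an element $g_b\in G_n$ such that $g_b(\gamma^{(i)})=\gamma^{(i+1)}$ for every core $\gamma$ of size $n-b$ and every $i$ modulo $b$.
\end{Theorem}

\begin{proof}
Choose $u_0>0$ outside the finite set excluded in Lemma~\ref{lem:pencil}, and so small that Proposition~\ref{prp:labels} applies for $|u|\le u_0$ and small $x$. Push the circle $\PP^1(\RR)$ slightly into the complex domain, keeping $u_0$ fixed, to obtain a loop $\Gamma$ which avoids that finite set and $\infty$. By Lemma~\ref{lem:real}, continuation along $\Gamma$ sends $e_{\gamma^{(i)}}(u_0,0)$ to $e_{\gamma^{(i+1)}}(u_0,0)$.

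These eigenvalues of $M(u,0)$ are simple at every point of the compact loop $\Gamma$. So for small $x_0\ne0$ they deform to simple eigenvalues of $M(u,x_0)$ along $\Gamma$, with the same monodromy. By Proposition~\ref{prp:labels} their values at $u_0$ are the $e_{\gamma^{(i)}}(u_0,x_0)$.

Keep $x=x_0$ fixed, and let $u$ run from $0$ to $u_0$, around $\Gamma$, and back to $0$. For small $x_0$ a closed disc containing this path maps into $B$. The point $u=0$ maps into $B_0\subset B^\circ$, so only finitely many points of the disc lie outside $B^\circ$. A further small deformation avoids them. We obtain a loop in $B^\circ$, based at a point of $B_0$, which sends $e_{\gamma^{(i)}}$ to $e_{\gamma^{(i+1)}}$. By Section~\ref{sec:monodromy} it gives an element of $G_n$.
\end{proof}

\begin{Example}
Let $n=4$. For $b=4$ and $b=3$ we get the cycles
\[
(1^4)\mapsto(2,1,1)\mapsto(3,1)\mapsto(4)\mapsto(1^4),\qquad
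(1^4)\mapsto(2,2)\mapsto(4)\mapsto(1^4).
\]
The second comes from the block of $\gamma=(1)$, for which $P_\gamma=y^3-36y$.
\end{Example}

\section{The Galois group and its consequences}\label{sec:proofs}

In this section we determine $G_n$, and then use it to prove the two conjectures.

\subsection{Proof of Theorem~\ref{thm:galois}}

We may assume $n\ge2$. Call two partitions of $n$ equivalent if they are equal or if their transposition lies in $G_n$. This is an equivalence relation, and it is preserved by $G_n$. Let $\Delta$ be the class of $(n)$. If an element of $G_n$ sends one member of $\Delta$ into $\Delta$, then it preserves $\Delta$. We show that every partition $\lambda$ lies in $\Delta$, by descending induction on its largest hook length $b$. Note that $2\le b\le n$.

The partitions with $b=n$ are the hooks, which form the block of the empty core. By Corollary~\ref{cor:transposition} we have $(n-1,1)\in\Delta$, and $g_n$ sends $(n-1,1)$ to $(n)$. So $g_n$ preserves $\Delta$. It permutes the hooks cyclically, so they all lie in $\Delta$.

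Now let $b<n$. The largest hook length occurs only once, so $\lambda$ has weight one with respect to $b$. It lies in the block of a core $\gamma$ of size $n-b>0$. By Lemma~\ref{lem:blocks}(ii), both $\gamma^{(1)}$ and $\gamma^{(b)}$ have a hook longer than $b$, so both lie in $\Delta$ by induction. Since $g_b(\gamma^{(b)})=\gamma^{(1)}$, the element $g_b$ preserves $\Delta$. It permutes the block cyclically, so $\lambda\in\Delta$.

Thus $G_n$ contains every transposition. \qed

\subsection{Proof of Theorem~\ref{thm:wronskian}}

Suppose $\sum_\lambda r_\lambda e_\lambda=r$ with $r_\lambda,r\in\KK$. Applying the transposition of $\lambda$ and $\nu$ and subtracting gives $(r_\lambda-r_\nu)(e_\lambda-e_\nu)=0$. So all $r_\lambda$ have the same value $r'$, and $r'\tr M=r$. By \eqref{eq:M},
\[
\tr M=\hbar\sum_{|\mu|=n}\sum_i\mu_i\,\omega_{\mu_i}(z).
\]
At a primitive $n$-th root of unity, only the term $\mu=(n)$ has a pole. Hence $\tr M\notin\KK$ and $r'=r=0$.

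The kernel of $(q\,d/dq)^j$ on $\KK[[q]]$ is contained in $\KK$. So the $N$ series $(q\,d/dq)^je_\lambda$ are linearly independent over $\KK$. This is the field of constants of the differential field $\KK((q))$, so their Wronskian is not zero. \qed

\subsection{Toric surfaces}

Let $S$ be as in Theorem~\ref{thm:generation}, with torus $T$. Let $\sigma_1,\ldots,\sigma_r$ be the two dimensional cones of its fan and $o_1,\ldots,o_r$ the corresponding fixed points. Let $v_i,v_i'$ be the primitive generators of $\sigma_i$. The dual basis $a_i,a_i'$ consists of the tangent weights at $o_i$. These are independent linear forms in $t_1,t_2$. A superscript $[i]$ will denote the substitution $(t_1,t_2)\mapsto(a_i,a'_i)$, which is an automorphism of $\KK$.

The divisor classes on $\Hilb_n(S)$ are spanned by $D$ and the classes $E^{(n)}$, where $E$ runs over the toric divisors of $S$. Here $E^{(n)}$ is pulled back from the divisor of cycles meeting $E$ in $\Sym^nS$. The quantum product is a series in $q$ and in variables $s^\beta$, where $\beta$ is an effective curve class on $S$. Setting $s=0$ means keeping the terms with $\beta=0$.

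The next lemma is the usual reduction of the punctual contributions to the plane, used for $A_\ell$ in \cite{MOb1}.

\begin{Lemma}\label{lem:punctual}
At $s=0$ the localised equivariant quantum cohomology of $\Hilb_n(S)$ decomposes as
\[
\bigoplus_{n_1+\dots+n_r=n}\Lambda_{n_1}\otimes\dots\otimes\Lambda_{n_r}\otimes\KK[[z]].
\]
On each summand $(-D)*$ is the sum of the operators $M^{[i]}$, acting on the $i$-th factor. The operator $E^{(n)}*$ is the scalar $\sum_in_i\,[E]|_{o_i}$.
\end{Lemma}

\begin{proof}
A connected curve with $\beta=0$ has degree zero against the pullback of an ample class from $\Sym^nS$, so it is contracted by the Hilbert--Chow morphism. A stable map of such a class which is fixed by $T$ therefore lies over a fixed cycle $\sum n_io_i$. The formal neighbourhood of the fibre over this cycle is equivariantly isomorphic to that of the punctual locus in $\prod_i\Hilb_{n_i}(\CC^2)$, where $T$ acts on the $i$-th plane with weights $a_i,a_i'$.

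By virtual localisation \cite{GP}, the algebra at $s=0$ is the direct sum of the quantum cohomology rings of these products. By the product formula \cite{Behrend}, each summand is the tensor product of the rings of the factors. The class $D$ restricts to the sum of the classes $D$ of the factors. The class $E^{(n)}$ is pulled back from $\Sym^nS$, so on the fixed points over $\sum n_io_i$ it is the stated constant.
\end{proof}

\begin{Lemma}\label{lem:sizes}
The linear forms $\sum_in_i\,[E]|_{o_i}$, as $E$ varies, determine $n_1,\ldots,n_r$.
\end{Lemma}

\begin{proof}
Suppose that $\sum_ik_i[E]|_{o_i}=0$ for every $E$, where $k_i\in\ZZ$. The restriction $[E]|_{o_i}$ is the normal weight of $E$ if $o_i\in E$, and is zero otherwise. So if a toric divisor joins $o_i$ to $o_j$, then $k_i=0$ if and only if $k_j=0$. Any two fixed points are joined by a chain of such divisors, so it is enough to find one $i$ with $k_i=0$.

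If $S$ is not compact, take $E$ containing only one fixed point. If $S$ is compact then it is not $\PP^1\times\PP^1$, so some toric divisor $E$ has nonzero self-intersection. Its two normal weights differ by a nonzero multiple of its tangent weight, so they are linearly independent.
\end{proof}

\begin{Lemma}\label{lem:fields}
If $m\ge2$ and $i\ne j$, then $L_m^{[i]}$ and $L_m^{[j]}$ are different subfields of $\KK((z))$.
\end{Lemma}

\begin{proof}
Suppose both fields equal $L$. We show that $\sigma_j=-\sigma_i$, contrary to our hypothesis on $S$.

First let $m\ge3$. Let $R$ be the set of nonzero $\tau\in\RR^2$ with $L\not\subset F_\tau$. Let $Q^i$ be the cone spanned by the primitive vectors
\[
f_i=(m-1)v_i+v_i',\qquad f_i'=v_i+(m-1)v_i'.
\]
By Proposition~\ref{prp:ramification}, $R$ contains $\pm f_i$ and $\pm f_i'$, and is contained in $Q^i\cup-Q^i$. The same holds for $j$. The vectors $f_i,f_i'$ are interior to $\sigma_i$, so they do not lie in $Q^j\subset\sigma_j$. Hence they lie in $-Q^j$, and $Q^i\subset-Q^j$. By symmetry $Q^i=-Q^j$, so $\{f_i,f'_i\}=\{-f_j,-f_j'\}$. Since $(m-1)^2\ne1$ we can solve for the generators, and we find $\{v_i,v_i'\}=\{-v_j,-v_j'\}$.

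Now let $m=2$ and put $\phi=(1-z)/(1+z)$, so that $\KK(z)=\KK(\phi)$. The characteristic polynomial of $M$ on $\Lambda_2$ is $y^2-\hbar\phi y+t_1t_2$. So $L_2$ is obtained by adjoining a square root of $\phi^2-4t_1t_2/\hbar^2$. This is a monic squarefree polynomial in $\phi$, so it is determined by the field. Therefore
\[
\frac{a_ia_i'}{(a_i+a_i')^2}=\frac{a_ja_j'}{(a_j+a_j')^2}.
\]
The weights are primitive integral forms, so comparing numerators gives $\{a_j,a_j'\}=\{\pm a_i,\pm a_i'\}$. Comparing denominators shows that the two signs agree. As $\sigma_j\ne\sigma_i$, both are negative.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generation}}

We first show that the joint spectrum is simple at $s=0$. By Lemmas~\ref{lem:punctual} and~\ref{lem:sizes}, the operators $E^{(n)}*$ separate the summands. Fix a summand $(n_1,\ldots,n_r)$. Suppose two eigenvalues of $(-D)*$ on it coincide, that is
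\begin{equation}\label{eq:relation}
\sum_{i=1}^r\bigl(e^{[i]}_{\lambda^i}-e^{[i]}_{\nu^i}\bigr)=0
\end{equation}
for some partitions $\lambda^i$ and $\nu^i$ of $n_i$. We must show that $\lambda^i=\nu^i$ for all $i$. We may discard the indices with $n_i\le1$.

Let $G$ be the Galois group over $\KK(z)$ of the compositum of the fields $L_{n_i}^{[i]}$ in $\KK((z))$. Let $U_i$ be the complex span of the differences $e^{[i]}_\lambda-e^{[i]}_\nu$ with $|\lambda|=|\nu|=n_i$. By Theorem~\ref{thm:galois}, $G$ acts on the $e_\lambda^{[i]}$ through the full symmetric group. So $U_i$ is a nonzero quotient of the standard representation of that group. It is therefore an irreducible $G$-module, and its dimension is one less than the number of partitions of $n_i$. Its kernel is the subgroup fixing $L^{[i]}_{n_i}$.

If $U_i\cong U_j$, then comparing dimensions gives $n_i=n_j$, and comparing kernels gives $L^{[i]}_{n_i}=L^{[j]}_{n_j}$. By Lemma~\ref{lem:fields} this forces $i=j$. A sum of pairwise non-isomorphic irreducible submodules is direct, so every term of \eqref{eq:relation} vanishes. The eigenvalues of $M$ are distinct, so $\lambda^i=\nu^i$.

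It follows that some complex linear combination $\delta$ of divisors has distinct eigenvalues at $s=0$. The discriminant of the characteristic polynomial of $\delta*$ is then a series in $s$ with nonzero constant term. So $\delta*$ has distinct eigenvalues over an algebraic closure of the fraction field of the coefficient ring. The degree of its minimal polynomial is the rank of the cohomology, and so the powers of $\delta$ span. \qed

\begin{Remark}
The hypothesis on the fan is needed for this argument. If $\sigma_j=-\sigma_i$, then $e^{[j]}_\lambda=-e^{[i]}_\lambda$ for a suitable ordering of the weights. For $n\ge4$ the divisors then have repeated joint eigenvalues at $s=0$. We do not know whether the terms with $\beta\ne0$ separate them. Nor does the argument apply to resolutions of types $D$ and $E$, which are not toric.
\end{Remark}

\end{document}
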